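\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pD}{{}^{p}D}
\newcommand{\ULA}{\mathrm{ULA}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\RHom}{R\mathrm{Hom}}
\newcommand{\pr}{\mathrm{pr}}
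\newcommand{\act}{\mathrm{act}}

\begin{document}

\title{Fourier inversion and perversity for Banach--Colmez stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\ell$-adic Fourier transform of Ansch\"utz and Le Bras is an equivalence for the Banach--Colmez stack of every perfect complex on a relative Fargues--Fontaine curve, over every small v-stack. We construct a perverse $t$-structure on the universally locally acyclic sheaves on these stacks, and on rigid spaces, and show that the Fourier transform is $t$-exact. On the category of all \'etale sheaves, no non-degenerate local $t$-structure in which the constant sheaf is bounded above has this property.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix two distinct primes $p$ and $\ell$.

Over a variety of characteristic $p$, Deligne's Fourier transform relates the $\ell$-adic sheaves on a vector bundle to those on the dual bundle. Its applications rest on three facts, cf.\ \cite{Lau}: it is an equivalence, it commutes with Verdier duality, and it is exact for the perverse $t$-structure. Feng, Yun and Zhang \cite{FYZ} extended the transform from vector bundles to perfect complexes; see also \cite{Kha}.

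Let $E$ be a non-archimedean local field of residue characteristic $p$, let $S$ be a small v-stack, and let $X_S$ be the relative Fargues--Fontaine curve. Ansch\"utz and Le Bras \cite{ALB} constructed an analytic version of the transform, in which Banach--Colmez spaces replace vector bundles. They proved the first two facts for the Banach--Colmez space of a flat coherent sheaf on $X_S$ with positive slopes, for a pro-\'etale $\underline E$-local system, and for the duals of these. They left open the case of stacks which mix the two types over a general base. They also left open the third fact, and even its formulation, because perverse sheaves on diamonds were not available. This paper treats both questions.

For a perfect complex $K$ on $X_S$, let $\BC(K)$ be the higher v-stack associated with $T\mapsto \tau_{\le 0}R\Gamma(X_T,K)$. Put $K^D=K^\vee[1]$, $\cG=\BC(K)$ and $\cG^\vee=\BC(K^D)$. Evaluation gives a pairing
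\[
\cG^\vee\times_S\cG\to \BC(\cO[1])=[S/\underline E],
\]
along which a non-trivial character $\psi\colon E\to\Lambda^\times$ pulls back to a rank one local system $\cL_\psi$. With $\pi,\pi^\vee$ the projections to $\cG$ and $\cG^\vee$, the Fourier transform is
\[
\cF_\psi\colon D(\cG)\to D(\cG^\vee),\qquad A\mapsto \pi^\vee_!(\pi^*A\otimes\cL_\psi)[\deg K].
\]
The same kernel defines a functor $\cF^\vee_\psi$ in the other direction.

To speak of perversity we attach a dimension $d(x)$ to each rank one point $x$ of a geometric fibre of $\cG$. For a diamond it is the Abhyankar dimension of the residue field. Inside the category $D^{\ULA}(\cG/S)$ of universally locally acyclic (ULA) complexes, let $\pD^{\le0}$ consist of those $A$ whose stalk at each such $x$ lies in degrees $\le -d(x)$. Let $\pD^{\ge0}$ consist of those $A$ whose Verdier dual $\D A$ lies in $\pD^{\le 0}$.

\begin{theorem}\label{main}
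Let $S$ be a small v-stack and let $K$ be any perfect complex on $X_S$.
\begin{enumerate}
\item The functor $\cF_\psi$ is an equivalence, and it identifies the ULA complexes on the two sides. There is a rank one local system $\chi$ on $S$ such that
\[
\cF_\psi^{-1}\cong\chi\otimes\cF^\vee_{\psi^{-1}},\qquad \D\circ\cF_\psi\cong\chi\otimes\cF_{\psi^{-1}}\circ\D .
\]
\item Suppose that $\Lambda$ is a field. Then $(\pD^{\le0},\pD^{\ge0})$ is a $t$-structure on $D^{\ULA}(\cG/S)$, and $\cF_\psi$ is $t$-exact. In particular it is an equivalence between the abelian categories of perverse sheaves on $\cG$ and on $\cG^\vee$.
\end{enumerate}
\end{theorem}

There is no condition on the slopes of $K$, on its amplitude, or on the base. Part (2) cannot be extended to all \'etale sheaves: already on the affine line, no reasonable local $t$-structure on $D(\cG)$ is preserved by $\cF_\psi$ (Proposition \ref{nogo}).

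Part (1) is deduced from the case of positive vector bundles, due to \cite{ALB}, by using stupid truncations as in \cite{FYZ,Kha}. Most of the work lies in part (2). A ULA complex need not be Zariski-constructible and can have stalks of infinite dimension (Example \ref{infinite}), so we cannot argue by stratification. The method also gives a result on rigid spaces.

\begin{theorem}\label{rigid}
Let $X$ be a rigid space over a complete algebraically closed non-archimedean field $C$ of residue characteristic $p$, and let $\Lambda$ be a field of characteristic $\ell$. Then $(\pD^{\le0},\pD^{\ge0})$ is a $t$-structure on $D^{\ULA}(X/C)$. If $X$ is affinoid and $A\in\pD^{\le0}$, the groups $H^n(X,A)$ are finite-dimensional and vanish for $n>0$.
\end{theorem}

We construct the truncations on a polydisc. On every smaller polydisc we truncate the nearby cycles, using the relative perverse $t$-structure of Hansen--Scholze \cite{HS}. The difficulty is to show that the results for different radii are compatible. We prove that compatibility is a constructible condition on the radius, and that it depends only on the underlying real number. Since an interval is connected, it always holds. The argument is in the spirit of the non-characteristic deformation lemma \cite[\S2.7]{KS}.

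The closest earlier results on perversity are the following.
\begin{itemize}
\item Ramero \cite{Ram1,Ram2} introduced the transform on the affine line over a $p$-adic field, and showed that it preserves perverse sheaves with bounded ramification.
\item Bhatt and Hansen \cite{BH} defined the perverse $t$-structure on Zariski-constructible complexes in characteristic $0$. On such complexes our support condition is the usual one. Artin vanishing for sheaves of algebraic origin on affinoids is the subject of \cite{Han,BM,GZ}; we do not use these results.
\item The idea of measuring perversity by nearby cycles on formal models appears in the work of Caraiani and Scholze \cite{CS}.
\end{itemize}
We work throughout with torsion coefficients and with perversity relative to $S$. We do not know whether every dualizable nice stack in $E$-vector spaces, in the sense of \cite{ALB}, comes from a perfect complex.

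\subsection*{Notations and conventions}
The ring $\Lambda$ is killed by a power of $\ell$. The character $\psi$ is locally constant, and $\psi(x)-1$ is a unit for some $x\in E$. We write $D(X)$ for $D_{\mathrm{\acute et}}(X,\Lambda)$, all functors are derived, and constructible means perfect-constructible. A complex on a base and its pullbacks are denoted by the same letter. For a closed subset $Z$ we write $\Lambda_Z$ for the constant sheaf on $Z$ extended by zero. A \emph{geometric point} is a space $\Spa(C,C^+)$ with $C$ complete algebraically closed and $C^+$ an open bounded valuation subring. It has \emph{rank one} if $C^+=\cO_C$. Smooth means $\ell$-cohomologically smooth.

We use the six functors of \cite{Sch}, extended to higher v-stacks by applying \cite[Theorem 3.4.11]{HM} to the site of affinoid perfectoid spaces. The resulting class of \emph{$!$-able} morphisms is stable under composition, base change and diagonals. Membership can be tested after base change to affinoid perfectoid spaces, and locally for smooth covers of the source or the target. The class contains the Banach--Colmez spaces of positive or negative vector bundles, since these are locally quotients of perfectoid polydiscs by locally pro-$p$ groups, cf.\ \cite[\S II.3]{FS}.

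Let $f\colon X\to S$ be a compactifiable map of locally spatial diamonds of finite transcendence dimension. By \cite[Definition IV.2.1, Proposition IV.2.4]{FS}, a complex $A$ on $X$ is ULA if and only if it is overconvergent and, after any base change to a strictly totally disconnected space, $f_!(A\otimes u_!\Lambda)$ is constructible for every separated \'etale map $u$ with quasi-compact source. Equivalently, $A$ is a left adjoint in the $2$-category of kernels over $S$ \cite[Theorem IV.2.23]{FS}. On stacks we take this as the definition, as in \cite{HM}. The property is v-local on $S$ and smooth-local on $X$, and it is preserved and reflected by pushforward along a closed immersion. On ULA complexes, the relative Verdier duality $\D$ is an involution and commutes with base change.

\section{Perverse sheaves on polydiscs}

In this section $\Lambda$ is a field, and perfectoid spaces may have characteristic $0$ or $p$. We construct the perverse $t$-structure on a relative polydisc and deduce Theorem \ref{rigid}.

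\subsection{The support condition}

Let $X$ be a locally spatial diamond over a rank one geometric point $\Spa(C,\cO_C)$. A rank one point $x$ of $X$ is the image of a quasi-pro-\'etale map $\Spa(C_x,\cO_{C_x})\to X$ with $C_x$ algebraically closed. If $k_x$ and $k$ are the residue fields of $C_x$ and $C$, put
\[
d(x)=\operatorname{trdeg}(k_x/k)+\dim_{\mathbb Q}\bigl(|C_x^\times|/|C^\times|\bigr).
\]
This number is additive in towers of fields and unchanged by quasi-pro-\'etale maps. On a rigid space its maximum is the dimension, by Abhyankar's inequality.

For any extension $C'/C$, the point $x$ has a preimage $x'$ in $X_{C'}$ with $d(x')\ge d(x)$. Indeed, choose $d(x)$ elements of $C_x$ which define a monomial valuation over $C$, and take $x'$ above the monomial valuation over $C'$ with the same radii.

\begin{definition}\label{support}
Let $X\to S$ be a morphism whose fibres carry a function $d$. A complex $A$ on $X$ satisfies the \emph{support condition} if
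\[
H^n(A_x)=0\qquad\text{for } n>-d(x),
\]
for every rank one geometric point $s\to S$ and every rank one point $x$ of $X_s$. We let $\pD^{\le0}\subset D^{\ULA}(X/S)$ consist of the complexes satisfying it, and we put $\pD^{\ge0}=\D(\pD^{\le0})$.
\end{definition}

Both conditions are stable under base change, v-local on $S$ and local on $X$. So the assertion that they form a $t$-structure can be checked on a basis for these topologies. Indeed, the complex $\RHom(A,B)$ is a limit of local ones, which gives orthogonality. The local truncation triangles are then unique, and hence they glue. For the same reason truncation commutes with base change and with automorphisms of $X$ over $S$.

Fix $N\ge0$ and let $f\colon\B_S\to S$ be the closed unit polydisc of dimension $N$.

\begin{theorem}\label{polydisc}
The pair $(\pD^{\le0},\pD^{\ge0})$ is a $t$-structure on $D^{\ULA}(\B_S/S)$. If a ULA complex vanishes on an open subset, so do its truncations.
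\end{theorem}

For the proof we take $S$ affinoid perfectoid, with a pseudo-uniformizer $\varpi$. In the rest of this section, $T$ and $T'$ denote strictly totally disconnected spaces over $S$. On $\B_T$, the constructible complexes are the compact objects, and they form the thick subcategory generated by the sheaves $u_!\Lambda$ as above \cite[Proposition 20.17]{Sch}.

\subsection{Nearby cycles}

For $T=\Spa(R,R^+)$ put $\bar T=\Spec(R^+/R^{\circ\circ})$. The connected components of $T$ are geometric points. Those of $\bar T$ are spectra of valuation rings with algebraically closed fraction field. We have $|T|=|\bar T|$ and $D(T)=D(\bar T)$.

Let $\bar f\colon\A_{\bar T}\to\bar T$ be the affine space of dimension $N$. Lifting \'etale maps defines the specialization morphism $\lambda$ from the \'etale site of $\B_T$ to that of $\A_{\bar T}$, and we put $\Psi=\lambda_*$. The same notation is used for the completion of any $R^+$-scheme of finite presentation. We need three known results.
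\begin{enumerate}
\item[(a)] Let $T=\Spa(C,C^+)$ be a geometric point. Then $\Psi$ commutes with restriction to a closed subscheme of the special fibre \cite[3.5.8--3.5.11]{Hub}. Hence the stalk of $\Psi A$ above a point $z$ depends only on the restriction of $A$ to $\lambda^{-1}(z)$, and $\Psi(A\otimes\lambda^*M)\cong\Psi A\otimes M$. For the completion of a $C^+$-scheme, $\Psi\Lambda$ is the restriction to the special fibre of the pushforward of $\Lambda$ from the generic fibre of that scheme \cite[Theorem 3.5.13]{Hub}.
\item[(b)] There is a $t$-structure on $D(\A_{\bar T})$ whose two halves are given by the usual perversity conditions on all geometric fibres over $\bar T$. Its truncations preserve constructibility \cite[Theorem 1.1]{HS}. We write $M^-\to M\to M^+$ for the truncation triangle in degrees $\le0$ and $\ge1$. It commutes with base change.
\item[(c)] Consider a separated scheme of finite presentation over a valuation ring with algebraically closed fraction field. On constructible complexes, pushforward from the generic fibre commutes with flat base change to another such ring. It preserves constructibility and commutes with the truncations in (b) \cite[Theorems 1.7 and 1.9]{HS}.
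\end{enumerate}

\begin{lemma}\label{nearby}
\begin{enumerate}
\item The functor $\Psi$ commutes with colimits and with every base change $T'\to T$.
\item We have $\Psi(A\otimes\lambda^*M)\cong\Psi A\otimes M$, $\Psi\Lambda\cong\Lambda$ and $f_!\cong\bar f_!\Psi$. In particular $\lambda^*$ is fully faithful.
\item If $T$ is a rank one geometric point, then $\Psi\D\cong\D\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sites are coherent and of bounded cohomological dimension, so $\Psi$ commutes with colimits. It also commutes with restriction to a connected component of $T$ \cite[Proposition 14.9]{Sch}. We may therefore suppose that $T=\Spa(C,C^+)$ and $T'$ are geometric points.

Now (a) gives the projection formula. It also gives $\Psi\Lambda\cong\Lambda$, as affine space is smooth. The projection formula on $\mathbb P^N$ shows that $\Psi$ commutes with extension by zero from affine space, which gives the formula for $f_!$. This proves (2).

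It suffices to check base change on the generators $u_!\Lambda$, where $u\colon U\to\B_T$ is \'etale and $U$ is cut out by polynomial equations in a polydisc over $\B_T$, cf.\ \cite[\S1.7]{Hub}. These equations define an affine scheme $\mathcal U$ over $\A^N_{C^+}$ whose completion has generic fibre $U$. After homogenizing them, $\mathcal U$ is open in a projective $\A^N_{C^+}$-scheme. The projection formula on the latter gives $\Psi u_!\Lambda\cong\bar u_!\Psi\Lambda$, and this commutes with base change by (a) and (c).

Finally, (3) follows from (2), since naturally in $M$ we have
\[
\RHom(M,\Psi\D A)\cong R\Gamma_c(\lambda^*M\otimes A)^\vee\cong R\Gamma_c(M\otimes\Psi A)^\vee\cong\RHom(M,\D\Psi A).\qedhere
\]
\end{proof}

\subsection{Averaging over small polydiscs}

A \emph{scale} over $S$ is an $N$-tuple $t=(t_i)$ of elements of $\cO^+(S)\cap\cO(S)^\times$. We write $t\le s$ if $t/s$ is again a scale, and we regard $\varpi^n$ as a scale with all entries equal. For $a\in\B(T)$ and a scale $t$ over $T$, let $\iota_{a,t}\colon\B_T\to\B_T$ be the open immersion $y\mapsto a+ty$, and put
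\[
\Psi_{a,t}A=\Psi(\iota_{a,t}^*A_T)\in D(\A_{\bar T}).
\]
The subset $\Delta_t=\{|y_i|<|t_i|\text{ for all }i\}$ of $|\B_S|$ is closed and constructible. Using convolution with proper supports on the group $\B_S$, we define
\[
c_tA=A*\Lambda_{\Delta_t}.
\]
Restriction from $\Delta_t$ to the origin gives a natural map $c_tA\to A$. The complex $c_tA$ plays the role of the invariants of a smooth representation under a compact open subgroup.

\begin{lemma}\label{average}
\begin{enumerate}
\item We have $\iota_{a,t}^*c_tA\cong\lambda^*\Psi_{a,t}A$, and hence $\Psi_{a,t}c_tA\cong\Psi_{a,t}A$.
\item If $t\le s$, the map $c_sc_tA\to c_sA$ is an isomorphism. Moreover $A\cong\varinjlim_n c_{\varpi^n}A$.
\item A complex $A$ is ULA if and only if it is overconvergent and every $c_tA$ is constructible.
\item If $A$ is ULA or constructible, then every $\Psi_{a,t}A$ is constructible.
\end{enumerate}
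\end{lemma}

\begin{proof}
(1) Since $\iota_{a,t}^*c_t\cong c_1\iota_{a,t}^*$, we may take $S=T$, $a=0$ and $t=1$. We have $\Delta_1=\lambda^{-1}(0)$. For $b\in\B(T')$ with reduction $\bar b$, Lemma \ref{nearby} gives
\[
b^*c_1A\cong f_!(A_{T'}\otimes\Lambda_{b+\Delta_1})\cong\bar b^*\Psi A_{T'}\cong b^*\lambda^*\Psi A.
\]
It follows that both maps $\lambda^*\Psi A\leftarrow c_1\lambda^*\Psi A\to c_1A$ are isomorphisms.

(2) The shear $(y,y')\mapsto(y+y',y')$ preserves $\Delta_s\times\Delta_t$, and $f_!\Lambda_{\Delta_t}\cong\Lambda$ by Lemma \ref{nearby}. Hence $\Lambda_{\Delta_s}*\Lambda_{\Delta_t}\cong\Lambda_{\Delta_s}$. The second assertion holds because the $\Delta_{\varpi^n}$ intersect in the zero section.

(3) If $A$ is ULA, then $f_!(A\otimes-)$ preserves constructibility after any base change. The displayed formula, with $\Delta_t$ in place of $\Delta_1$, shows that $c_tA$ is constructible on every $T'$. Hence it is constructible \cite[Proposition 20.13]{Sch}.

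Conversely, let $B$ be constructible on $\B_T$. It is compact, so by (2) it is a retract of $c_tB$ for some $t=\varpi^n$. Thus $f_!(A\otimes B)$ is a retract of
\[
f_!(A\otimes c_tB)\cong f_!(c_tA\otimes B).
\]
This complex is constructible, because $f$ is quasi-compact and smooth \cite[Proposition 23.12]{Sch}.

(4) In both cases $c_tA$ is constructible; in the second, use that addition is quasi-compact and smooth. So $\lambda^*\Psi_{a,t}A$ is compact. As $\lambda^*$ is fully faithful and commutes with colimits, $\Psi_{a,t}A$ is compact, hence constructible.
\end{proof}

We say that $A$ is \emph{in degrees $\le0$ at scale $t$} if $\Psi_{a,t}A$ is in degrees $\le0$ for the $t$-structure (b), for all $T$ and all $a\in\B(T)$. We define being in degrees $\ge n$ at scale $t$ in the same way. By ``at all scales'' we mean for all scales over all $T$.

\begin{lemma}\label{orth}
If $A$ is in degrees $\le0$ and $B$ is in degrees $\ge1$ at scale $t$, then $\RHom(c_tA,B)$ is in degrees $\ge1$.
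\end{lemma}

\begin{proof}
The map $\B\times\B\to\B$, $(a,y)\mapsto a+ty$, is a trivial bundle of polydiscs, so pullback along it is fully faithful. By descent in the variable $a$ and Lemma \ref{average}(1),
\[
\RHom(c_tA,B)\cong\varprojlim_{(T,a)}\RHom(\lambda^*\Psi_{a,t}A,\iota_{a,t}^*B)\cong\varprojlim_{(T,a)}\RHom(\Psi_{a,t}A,\Psi_{a,t}B).
\]
Every term is in degrees $\ge1$.
\end{proof}

\subsection{Construction of the truncations}

If $S=\Spa(C,C^+)$ is a geometric point, we write $j$ for the inclusion of $S^\circ=\Spa(C,\cO_C)$ and for its base changes. The functor $j_*$ is exact and commutes with base change \cite[Proposition 17.6]{Sch}. A ULA complex $A$ is overconvergent, so $A\cong j_*j^*A$. Consequently:
\begin{equation}\label{generic}
\begin{gathered}
\text{if $A$ is ULA and $T$ is a geometric point, then $\Psi_{a,t}A$ and}\\
\text{$(\Psi_{a,t}A)^\pm$ are the pushforwards of their generic fibres over $\bar T$.}
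\end{gathered}
\end{equation}
For the truncations we have used (c) and Lemma \ref{average}(4).

\begin{lemma}\label{rankone}
Let $S$ be a geometric point, $A$ a ULA complex and $t$ a scale. Fix a sign, and let $B$ be a complex with $\Psi_{a,t}B\cong(\Psi_{a,t}A)^\pm$ for all $(T,a)$. Then $c_tB\to c_tj_*j^*B$ is an isomorphism.
\end{lemma}

\begin{proof}
By Lemma \ref{average}(1) we may check this after applying $\Psi_{a,t}$, with $T$ a geometric point. The fibre product $T\times_SS^\circ$ corresponds to a localization $\bar j$ of $\bar T$, and $\Psi_{a,t}j_*j^*B\cong\bar j_*\bar j^*\Psi_{a,t}B$. By \eqref{generic} this equals $\Psi_{a,t}B$.
\end{proof}

The next proposition is the heart of the paper.

\begin{proposition}\label{trunc}
Let $A$ be ULA on $\B_S$. There is an exact triangle $A^-\to A\to A^+$ of ULA complexes such that $\Psi_{a,t}(A^\pm)\cong(\Psi_{a,t}A)^\pm$ for all $T$, $a$ and $t$.
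\end{proposition}

\begin{proof}
\emph{Step 1: truncation at one scale.} Fix a scale $t$. For $a\in\B(T)$, restrict the truncation triangle of $\Psi_{a,t}A$ to the zero section of $\A_{\bar T}$. This gives a triangle in $D(\bar T)=D(T)$ with middle term $a^*c_tA$. By Lemma \ref{nearby} and (b) it is compatible with base change in $T$. These triangles therefore descend to a triangle
\[
G_t^-\to c_tA\to G_t^+
\]
on $\B_S$. Its terms are constructible, by Lemma \ref{average}(4) and (b).

For $y\in\B(T)$, the complex $\Psi_{a+ty,t}A$ is the translate of $\Psi_{a,t}A$ by $\bar y$. Hence
\[
\iota_{a,t}^*G_t^\pm\cong\lambda^*(\Psi_{a,t}A)^\pm .
\]
So $c_tG_t^\pm\cong G_t^\pm$ and $\Psi_{a,t}G_t^\pm\cong(\Psi_{a,t}A)^\pm$. The construction commutes with base change. It is unchanged if the entries of $t$ are multiplied by units of $\cO^+$.

\emph{Step 2: comparison of scales.} We claim that for $t\le s$ there are isomorphisms $c_sG_t^\pm\cong G_s^\pm$, compatible with the maps to and from $c_sA$. By Lemma \ref{orth} it suffices to show that $G_t^-$ is in degrees $\le0$ and $G_t^+$ is in degrees $\ge1$ at scale $s$.

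This is a condition on the geometric fibres of $\Psi_{a,s}G_t^\pm$. Replace $A$ by $\iota_{a,s}^*A$ and $t$ by $t/s$. We are reduced to the case where $S=\Spa(C,C^+)$ is a geometric point, $s=1$ and $a=0$, and we must examine the closed fibre of $\Psi G_t^\pm$.

We let the scale move. Consider the quasi-compact polyannulus
\[
Y=\{v\in\B_S : |t_i|\le|v_i|\text{ for all }i\},
\]
and choose a surjection $T\to Y$. The coordinates $v$ form a scale over $T$. The complexes $\Psi G_v^\pm$ on $\A_{\bar T}$ are constructible by Lemma \ref{average}(4). Let $\Sigma\subset|T|=|\bar T|$ be the set of points where the fibre of $\Psi G_v^-$ is in perverse degrees $\le0$ and that of $\Psi G_v^+$ is in perverse degrees $\ge1$. Its complement is the image of the supports of $(\Psi G_v^-)^+$ and $(\Psi G_v^+)^-$. By (b) and Chevalley's theorem, $\Sigma$ is constructible.

Let $T_0\subset|T|$ be the fibre over the closed point of $S$. Taking real absolute values of the $v_i$ at the rank one generization defines a continuous surjection
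\[
r\colon T_0\to\prod_i\,[\,|t_i|,1\,]\subset\mathbb R^N .
\]
We check that $\Sigma\cap T_0$ is a union of fibres of $r$. Let $y_1,y_2\in T_0$ have the same image. There is a geometric point $T'=\Spa(C',C'^+)$ over $S$ with two $S$-maps to $T$, sending the closed point to $y_1$ and to $y_2$. They give two scales $v',v''$ over $T'$ whose ratios $v'_i/v''_i$ are units of $\cO_{C'}$. Hence $j^*G_{v'}^\pm\cong j^*G_{v''}^\pm$. Using Lemma \ref{rankone} and Lemma \ref{average}(2), we obtain
\[
c_1G_{v'}^\pm\cong c_1j_*j^*G_{v'}^\pm\cong c_1j_*j^*G_{v''}^\pm\cong c_1G_{v''}^\pm .
\]
Thus $\Psi G_{v'}^\pm\cong\Psi G_{v''}^\pm$, and $y_1\in\Sigma$ if and only if $y_2\in\Sigma$.

The sets $\Sigma\cap T_0$ and $T_0\setminus\Sigma$ are quasi-compact. Their images under $r$ are therefore closed, and we have just seen that they are disjoint. The target of $r$ is connected, so one of the two sets is empty. The points of $T_0$ where $v=1$ lie in $\Sigma$, by Step 1. Hence $T_0\subset\Sigma$. At the points where $v=t$, this is the claim.

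\emph{Step 3: passage to the limit.} Step 2 gives maps over $A$
\[
G^-_{\varpi^n}\cong c_{\varpi^n}G^-_{\varpi^{n+1}}\to G^-_{\varpi^{n+1}},
\]
which become isomorphisms under $c_{\varpi^n}$. Let $A^-$ be their colimit, and let $A^+$ be the cone of $A^-\to A$. A scale $s$ over any $T$ satisfies $\varpi^n\le s$ for large $n$. So Step 2 gives $c_sA^\pm\cong G_s^\pm$. This proves the formula for $\Psi_{a,s}(A^\pm)$, and shows that $c_sA^\pm$ is constructible.

Over any geometric point, Lemma \ref{rankone} now applies to $A^\pm$ at every scale. Passing to the colimit gives $A^\pm\cong j_*j^*A^\pm$. Hence $A^\pm$ is overconvergent, and it is ULA by Lemma \ref{average}(3).
\end{proof}

\subsection{Comparison with the support condition}

By Lemma \ref{average}(2), $A^+$ is the colimit of the $c_tA^+=G_t^+$ along any sequence of scales tending to $0$. So a ULA complex which is in degrees $\le0$ along such a sequence is in degrees $\le0$ at all scales.

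\begin{proposition}\label{compare}
A ULA complex $A$ on $\B_S$ is in degrees $\le0$ at all scales if and only if it satisfies the support condition.
\end{proposition}

\begin{proof}
Suppose first that $A$ is in degrees $\le0$ at all scales. We may assume that $S=\Spa(C,\cO_C)$. Let $x$ be a rank one point of $\B_S$ and let $\gamma\in H^n(A_x)$ be non-zero. We must show that $n\le-d(x)$. After enlarging $C$ and lifting $x$, we may assume that $|C^\times|=\mathbb R_{>0}$. Then $d(x)=\operatorname{trdeg}(k_x/k)$.

The class $\gamma$ comes from $H^n(U,A)$ for an affinoid \'etale neighbourhood $u\colon U\to\B^N$ of $x$. After shrinking $U$, there are functions in $\cO^+(U)$ whose reductions at $x$ form a transcendence basis of $k_x/k$. Choose a closed immersion $i=(u,w)\colon U\to\B^N\times\B^{N'}$ having these functions among the components of $w$. The complex $B=i_*u^*A$ is ULA.

As $u$ is \'etale and $U$ is quasi-compact, the implicit function theorem holds uniformly on $U$. That is, let $\delta\in C^\times$ be small, and let $\epsilon\in C^\times$ be small in terms of $\delta$. Then for every point $(a,b)$ of $U$, over any extension of $C$, the intersection
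\[
U\cap\bigl((a+\epsilon\B^N)\times(b+\delta\B^{N'})\bigr)
\]
is the graph of a map from the first factor to the second. After rescaling, a shear of the formal polydisc carries $\B^N\times0$ onto this graph. So the nearby cycles of $B$ on this polydisc are the pushforward of $\Psi_{a,\epsilon}A$ along a closed immersion. On polydiscs which miss $U$ they vanish. By \eqref{generic} and (c) it is enough to test over rank one points, so $B$ is in degrees $\le0$ at scale $(\epsilon,\delta)$.

These scales tend to $0$. Hence $B$ is in degrees $\le0$ at all scales, and in particular $\Psi B$ is in perverse degrees $\le0$. The point $z=\lambda(i(x))$ has transcendence degree at least $d(x)$ over $k$, so the stalk of $\Psi B$ above $z$ is in degrees $\le-d(x)$. The map $R\Gamma(U,A)\to A_x$ factors through this stalk. Therefore $n\le-d(x)$.

Conversely, suppose that $A$ satisfies the support condition. So does $A^-$, by the first part, and hence so does the cone $A^+$. Assume that $A^+\ne0$. Each $c_tA^+$ has stalks in degrees $\ge1-N$, so $A^+$ has a lowest non-zero cohomology sheaf, say in degree $n$. By overconvergence there are a rank one geometric point $T$ and $a\in\B(T)$ with $H^n(a^*A^+)\ne0$. By Lemma \ref{average}, there is a scale $t$ such that $M=\Psi_{a,t}A^+$ has $\cH^n(M)\ne0$.

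Since $\Psi$ is left exact, $\cH^n(M)$ is the lowest cohomology sheaf of $M$, and the map $\cH^n(M)[-n]\to M$ is non-zero. As $M$ is in perverse degrees $\ge1$, the source is not in perverse degrees $\le0$. So $\cH^n(M)$ has a non-zero stalk at a point $z$ of transcendence degree at least $1-n$. By (a), the sheaf $\cH^n(A^+)$ is non-zero at some point of $\iota_{a,t}(\lambda^{-1}(z))$. By overconvergence it is non-zero at the rank one generization $x$ of that point, and $d(x)\ge1-n$. This contradicts the support condition. Hence $A^+=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polydisc}]
Consider the ULA complexes which are in degrees $\le0$, resp.\ $\ge0$, at all scales. Lemma \ref{orth} and the formula $A\cong\varinjlim c_{\varpi^n}A$ give orthogonality, and Proposition \ref{trunc} gives truncation triangles. So these two classes form a $t$-structure.

By \eqref{generic} and (c), both conditions can be tested over rank one geometric points. By Lemma \ref{nearby}(3), they are then exchanged by $\D$. Proposition \ref{compare} now identifies the two classes with $\pD^{\le0}$ and $\pD^{\ge0}$.

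Finally, let $A$ vanish on an open subset, and let $a$ be a $T$-point of that subset. Then $\Psi_{a,t}A=0$ for small $t$, and so $a^*A^\pm=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We may assume that $X$ is affinoid, and choose a closed immersion $i\colon X\to\B_C$. Then $i_*$ identifies $D^{\ULA}(X/C)$ with the ULA complexes supported on $X$. It commutes with $\D$, and preserves and reflects the support condition. So Theorem \ref{polydisc} gives the $t$-structure.

If $A\in\pD^{\le0}$, then $\Psi i_*A$ is constructible and in perverse degrees $\le0$, by Lemma \ref{average} and Proposition \ref{compare}. Since $R\Gamma(X,A)=R\Gamma(\A_k,\Psi i_*A)$, the last assertion follows from Artin's theorem for the affine space \cite[Th\'eor\`eme 4.1.1]{BBD}.
\end{proof}

\section{The Fourier transform}

We return to a general coefficient ring $\Lambda$ and a perfect complex $K$ on $X_S$. As in \cite{ALB}, we write $R\tau_*K$ for the v-sheaf $T\mapsto R\Gamma(X_T,K)$. Thus $\BC(K)=\tau_{\le0}R\tau_*K$, and $\BC$ preserves cartesian squares. Zero sections are denoted by $e$. For a smooth group stack $f\colon H\to S$ we put $\omega_H=e^*f^!\Lambda$. A smooth map $g$ is called \emph{acyclic} if $g_!g^!\to\mathrm{id}$ is an isomorphism. This property is v-local on the target, and implies that $g^*$ is fully faithful.

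\subsection{Presentations}

Call a perfect complex $P$ \emph{elementary} if $P$ or $P^D$ is a vector bundle with positive slopes at all geometric points. In that case $R\tau_*P$ is a sheaf $W=\BC(P)$. It is separated, representable in locally spatial diamonds, smooth of dimension $\deg P$ and acyclic over $S$. Moreover, \'etale locally on a perfectoid base $S$, we have $H^n(X_T,P)=0$ for all $n>0$ and all affinoid perfectoid $T$. See \cite[Propositions II.3.4 and II.3.5]{FS} and the proof of \cite[Proposition V.2.1]{FS}.

\begin{definition}
A \emph{presentation} of $K$ is a finite decreasing filtration $\sigma^{\ge n}K$ with graded pieces $P^n[-n]$, where each $P^n$ is elementary. We put $\sigma^{\le n}K=K/\sigma^{\ge n+1}K$ and $W^n=\BC(P^n)$.
\end{definition}

The connecting maps make $W^\bullet$ a complex representing $R\tau_*K$. Dualizing gives a presentation of $K^D$, with terms $(P^{-n})^D$ and with $\sigma^{\ge0}(K^D)=(\sigma^{\le0}K)^D$.

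\begin{lemma}\label{present}
Let $S$ be affinoid perfectoid. Then $K$ has a presentation by positive vector bundles. After a v-cover of $S$, we can arrange that $W^0$ is an open polydisc. If $K$ is elementary, we can also arrange that $W^n=0$ for $n\ne-1,0$.
\end{lemma}

\begin{proof}
By \cite[\S2.2]{ALB}, $K$ is a complex of vector bundles in some degrees $[a,b]$. By ampleness \cite[Theorem II.2.6]{FS}, any vector bundle is a subbundle of some $\cO(n)^m$ with $n>0$, and the quotient is then positive. Push the complex out along such an embedding in degree $a$, then in degree $a+1$, and so on up to degree $b$. We get a complex $\cE^\bullet$ of positive bundles in degrees $[a,b+1]$. For elementary $K$ we get a complex in degrees $[-1,0]$; if $K$ is a positive bundle we simply keep it.

Next we may assume that $\cE^0$ has constant rank. Choose an odd integer $r\ge3$ with $r\ge2\operatorname{rk}\cE^0$. Let $\nu$ be the covering of $X_S$ attached to the unramified extension of $E$ of degree $r$. The slopes of $\nu^*\cE^0$ are at least $2$. Applying \cite[Proposition II.3.1]{FS} to $\nu^*\cE^0(-2)$ gives, v-locally, an exact sequence
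\[
0\to\cO(1)^{m'}\to\cO(2)^m\to\nu^*\cE^0\to0 .
\]
Push it forward and project from $\nu_*\nu^*\cE^0\cong(\cE^0)^r$ to $\cE^0$. We get a surjection $\cO(2/r)^m\to\cE^0$ with positive kernel. Replace $\cE^0$ by $\cO(2/r)^m$, and $\cE^{-1}$ by the fibre product of $\cE^{-1}$ and $\cO(2/r)^m$ over $\cE^0$. The new complex is quasi-isomorphic to the old one and has positive terms. Finally, $\BC(\cO(2/r))$ is an open polydisc by \cite[Proposition II.2.5]{FS}.
\end{proof}

Fix a presentation over an affinoid perfectoid $S$. Put
\[
Z=\BC(\sigma^{\ge0}K)=\ker(W^0\to W^1),\qquad H=\BC\bigl((\sigma^{\le-1}K)[-1]\bigr),
\]
and $h=\sum_{n<0}(-1)^{n+1}\deg P^n$. We have a cartesian square
\[
\xymatrix{
Z\ar[r]^-{i}\ar[d]_{q}&W^0\ar[d]^{q_1}\\
\BC(K)\ar[r]^-{i_1}&\BC(\sigma^{\le0}K).
}
\]
Its horizontal maps are closed immersions. Its vertical maps are $H$-torsors, because $R\tau_*(\sigma^{\le-1}K)$ lies in negative degrees. The group $W^{-1}$ acts on $W^0$ through the differential $\partial$. Let $\act,\pr\colon W^{-1}\times_SW^0\to W^0$ be the action and the projection.

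\begin{lemma}\label{embed}
\begin{enumerate}
\item The stack $\BC(K)$ is $!$-able over $S$. The maps $q$ and $q_1$ are smooth of dimension $h$ and acyclic.
\item We have $q_1^!q_{1!}B\cong\act_!\pr^!B\cong B*\partial_!\omega_{W^{-1}}$ for $B\in D(W^0)$.
\item The functor $\rho=i_!q^*\cong q_1^*i_{1!}\colon D(\BC(K))\to D(W^0)$ is fully faithful. Its image consists of the $B$ supported on $Z$ for which there is an isomorphism $\act^*B\cong\pr^*B$. It preserves and reflects the ULA property, and $\D\rho\cong\omega_H\otimes\rho\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use induction on the length of the presentation in negative degrees. The complex defining $H$ has a shorter one, with top term $P^{-1}$ in degree $0$. So $H$ is $!$-able, and $W^{-1}\to H$ is a smooth acyclic surjection. As $W^{-1}\to S$ is smooth and acyclic, so is $H\to S$, and its dimension is $h$.

Over an affinoid perfectoid space, the torsors $q$ and $q_1$ are trivial \'etale locally, by the vanishing of $H^n(X_T,P)$ recalled above. Hence they are $!$-able, smooth and acyclic. Since $Z$ is $!$-able, so is $\BC(K)$.

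(2) The fibre square of $q_1$ is $H\times_SW^0$. Base change gives the formula with $H$ in place of $W^{-1}$, and we may replace $H$ by $W^{-1}$ because $W^{-1}\to H$ is acyclic.

(3) Both $q_1^*$ and $i_{1!}$ are fully faithful. If $B$ is in the image of $q_1^*$, then clearly $\act^*B\cong\pr^*B$. Conversely, such an isomorphism gives $q_1^!q_{1!}B\cong\act_!\act^!B\cong B$ by (2), so $B$ is in that image. The description of the image of $\rho$ follows. The last assertions hold because $i$ is a closed immersion and $q$ is a smooth surjection with $q^!\cong\omega_H\otimes q^*$.
\end{proof}

In particular $\BC(K)\to S$ is $!$-able for every small v-stack $S$, and so $\cF_\psi$ is defined.

\subsection{Fourier inversion}

Write $F_K=F_{K,\psi}$ for $\cF_\psi$ without the shift, and $F^\vee_{K,\psi}$ for the functor with the same kernel in the other direction. Up to the inversion map, the latter is the transform of $K^D$. The following properties come from base change and the projection formula, exactly as in \cite[\S1.2.2]{Lau}:
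\begin{itemize}
\item $F_K$ commutes with base change in $S$, and turns convolution into tensor product;
\item for $u\colon K_1\to K_2$ with transpose $u^t$, we have $F_{K_2}\circ u_!\cong(u^t)^*\circ F_{K_1}$;
\item the kernel of $F_{K,\psi}\circ F^\vee_{K,\psi^{-1}}$ is the pullback of $F_K(\Lambda)$ along the difference map of $\cG^\vee$.
\end{itemize}
Our input from \cite[\S3.4]{ALB} is that for elementary $P$, the complex $F_P(\Lambda)$ is supported on the zero section. Since $W=\BC(P)$ is acyclic, this says that
\begin{equation}\label{elementary}
F_P(\omega_W)\cong e_!\Lambda .
\end{equation}
Applied to $P$ and to $P^D$, it shows that $F_P$ is an equivalence, and that $F^\vee_{P,\psi^{-1}}F_{P,\psi}$ is the twist by $\omega_{W^\vee}^{-1}$.

\begin{proof}[Proof of Theorem \ref{main}(1)]
\emph{Step 1: $F_K$ is an equivalence.} Suppose first that $S$ is affinoid perfectoid, and fix a presentation. Put $F=F_{P^0}$, and mark with a prime the objects attached to the dual presentation. Thus $Z'=\ker(\partial^t)\subset(W^0)^\vee$, $i'=q_1^t$ and $q'=i_1^t$.

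By \eqref{elementary}, we have $F(\partial_!\omega_{W^{-1}})\cong(\partial^t)^*e_!\Lambda\cong\Lambda_{Z'}$. Lemma \ref{embed}(2) then gives
\[
F(q_1^!q_{1!}B)\cong\Lambda_{Z'}\otimes F(B).
\]
So $B$ is in the image of $q_1^*$ if and only if $F(B)$ is supported on $Z'$. Hence the image of $\rho$ consists of the $B$ supported on $Z$ with $F(B)$ supported on $Z'$. The image of $\rho'$ has the symmetric description. By inversion for $P^0$, the functor $F$ identifies the two images.

Using $\omega_H\otimes q_{1!}q_1^*\cong\mathrm{id}$, we compute
\[
\rho'F_K\cong i'_!F_{\sigma^{\le0}K}\,i_{1!}\cong\omega_H\otimes i'_!F_{\sigma^{\le0}K}\,q_{1!}\,\rho\cong\omega_H\otimes i'_!i'^*F\rho .
\]
As $F\rho$ takes values in complexes supported on $Z'$, we obtain
\begin{equation}\label{intertwine}
\rho'\circ F_K\cong\omega_H\otimes F\circ\rho .
\end{equation}
Hence $F_K$ is an equivalence. By v-descent it is an equivalence for any $S$, and after base change to any higher v-stack over $S$.

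\emph{Step 2: the inverse.} Let $M=F_K^{-1}(e_!\Lambda)$. Make the base change $\cG\to S$, and let $x$ be the tautological section. The transform turns translation by $x$ into tensor product with the local system $\cL_\psi(-,x)$. That local system is trivial along the zero section, so tensoring with it fixes $e_!\Lambda$. Hence the base change of $M$ is isomorphic to its translate by $x$. Restricting this isomorphism to the zero section shows that $M$ is the pullback of $\omega=e^*M\in D(S)$.

Thus $\omega\otimes F_K(\Lambda)\cong e_!\Lambda$. It follows that the kernel of $F_{K,\psi}\circ(\omega\otimes F^\vee_{K,\psi^{-1}})$ is that of the identity. By symmetry, the kernel of $F_K$ also has a left inverse. So it is invertible in the $2$-category of kernels over $S$, with inverse $\omega\otimes F^\vee_{K,\psi^{-1}}$.

Since both transforms are equivalences, $\omega$ becomes invertible on $\cG^\vee$. Restricting to the zero section shows that $\omega$ is invertible. To find its degree, take a presentation locally, and combine \eqref{intertwine} with its analogue for $K^D$. This gives
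\[
\omega\cong\omega_{(W^0)^\vee}\otimes\omega_H^{-1}\otimes\omega_{H'}^{-1}.
\]
We have $\deg P^0-h-h'=\deg K$. So $\omega\cong\chi[2\deg K]$ for a rank one local system $\chi$, and the inversion formula follows.

\emph{Step 3: duality and local acyclicity.} The inverse of $F^\vee_{K,\psi^{-1}}$ is its right adjoint. Therefore
\begin{equation}\label{star}
\omega\otimes F_{K,\psi}(A)\cong\pi^\vee_*(\pi^!A\otimes\cL_\psi).
\end{equation}
The complex $\omega$ is the same for $\psi$ and $\psi^{-1}$, as one sees by applying the inversion map. On the other hand, $\D F_{K,\psi}(A)\cong\pi^\vee_*(\pi^!\D A\otimes\cL_{\psi^{-1}})$ by adjunction. Comparing with \eqref{star} gives the duality formula. Finally, composition with an invertible kernel preserves and reflects left adjoints, that is, ULA complexes.
\end{proof}

\begin{remark}
The twist $\chi$ cannot be omitted in general. For the affine line over an untilt it is a Tate twist. For the universal line bundle of degree $0$ over $[*/\underline{E}^\times]$, it is the character by which $E^\times$ scales Haar measure on $E$, up to inversion.
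\end{remark}

\subsection{Exactness for the perverse $t$-structure}

From now on $\Lambda$ is a field. We first define the function $d$ on $\BC(K)$, for $S=\Spa(C,\cO_C)$.

The cohomology sheaves $\cH^n$ of $R\tau_*K$ are Banach--Colmez spaces over $C$. These are locally spatial diamonds, and they form an abelian category on which the dimension is additive. Each is the quotient by some $\underline E^a$ of an extension of an affine space by some $\underline E^b$. See \cite{Col,LB}; for general $E$ one uses the classification of vector bundles and the full faithfulness of $R\tau_*$ from \cite[\S3.1]{ALB}. By additivity of $d$ in towers, the maximum of $d$ on a Banach--Colmez space is its dimension.

For a rank one point $x$ of $\BC(K)$ with image $\bar x$ in $\cH^0$, we set
\[
d(x)=d(\bar x)+\sum_{n<0}(-1)^n\dim\cH^n .
\]
Definition \ref{support} now applies to $\BC(K)\to S$, for any $S$.

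\begin{lemma}\label{shift}
For any presentation, the functor $\rho[h]$ preserves and reflects membership in $\pD^{\le0}$ and in $\pD^{\ge0}$.
\end{lemma}

\begin{proof}
By the duality formula in Lemma \ref{embed}(3), it suffices to treat the support condition. We may work over a rank one geometric point. The map $Z\to\cH^0$ is a torsor under the image $I$ of $W^{-1}\to W^0$. Additivity of the dimension gives
\[
h=\dim I-\sum_{n<0}(-1)^n\dim\cH^n .
\]
So the maximum of $d(z)$, over the points $z\in Z$ above $x$, is $d(\bar x)+\dim I=d(x)+h$. The stalk of $\rho A[h]$ at any such $z$ is $A_x[h]$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
\emph{Step 1: the $t$-structure.} The question is v-local on $S$. By Lemma \ref{present} we may take a presentation in which $W^0$ is an open polydisc. By Theorem \ref{polydisc} and gluing, $D^{\ULA}(W^0/S)$ has its perverse $t$-structure, and the same is true after any base change.

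By Lemmas \ref{embed} and \ref{shift}, it remains to see that truncation preserves the image of $\rho$. It preserves the condition of being supported on $Z$, by Theorem \ref{polydisc}. The map $\pr$ is a base change of $W^{-1}\to S$, and $\act$ differs from $\pr$ by an automorphism of $W^{-1}\times_SW^0$ over $W^{-1}$. So truncation commutes with both $\pr^*$ and $\act^*$. An isomorphism $\act^*B\cong\pr^*B$ therefore induces such isomorphisms for the truncations of $B$.

\emph{Step 2: reduction to a polydisc.} By the duality formula, it suffices to prove that $\cF_\psi$ preserves $\pD^{\le0}$ for every $\psi$. We may assume that $S=\Spa(C,\cO_C)$, and we may enlarge $C$. Take a presentation in which $W^0$ is an open polydisc. Since $\deg K=\deg P^0-h-h'$, formula \eqref{intertwine} reads
\[
\rho'[h']\circ\cF_\psi\cong F_{P^0}[\deg P^0]\circ\rho[h].
\]
By Lemma \ref{shift} we may thus assume that $K=P$ is elementary and that $W=\BC(P)$ is an open polydisc.

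\emph{Step 3: Artin vanishing.} Lemma \ref{present} applied to $P^D$ gives a smooth surjection $g\colon\widetilde W\to W^\vee$ from an open polydisc, of some dimension $m$. Let $A\in\pD^{\le0}$ on $W$, and put $B=g^*F_P(A)[m]$. This complex is ULA by part (1). By Lemma \ref{shift}, we must show that $B$ satisfies the support condition.

By Proposition \ref{compare}, it is enough that the nearby cycles of $B$ on every closed polydisc in $\widetilde W$ lie in perverse degrees $\le0$, after any extension of $C$. They are constructible. By the converse to Artin's theorem \cite[4.1.6]{BBD}, a constructible complex on $\A^m_k$ is in perverse degrees $\le0$ as soon as its cohomology on each affine \'etale $\A^m_k$-scheme is in degrees $\le0$. Such a scheme lifts to an affinoid. So it suffices to show that $R\Gamma(U,B)$ is in degrees $\le0$ for every affinoid $U$ which is \'etale over $\widetilde W$.

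The projection $\pi$ is smooth of dimension $\deg P$, so \eqref{star} becomes $F_P(A)\cong\pi^\vee_*(\pi^*A\otimes\cL_\psi)$. Smooth base change gives
\[
R\Gamma(U,B)\cong R\Gamma(U\times W,M),\qquad M=\pr_W^*A\otimes\cL_\psi[m].
\]
The complex $M$ is ULA. It satisfies the support condition, because $U$ has dimension $m$. Write $W$ as an increasing union of closed polydiscs $W_n$. By Theorem \ref{rigid}, each $R\Gamma(U\times W_n,M)$ is in degrees $\le0$ and has finite-dimensional cohomology groups. The Mittag-Leffler condition therefore holds, and the limit $R\Gamma(U\times W,M)$ is in degrees $\le0$.
\end{proof}

\section{Examples}

\subsection{The case of stacks in $E$-vector spaces}

Recall that a stack in $E$-vector spaces in the sense of \cite{ALB} is given by a complex of v-sheaves of $\underline E$-modules in degrees $[-1,0]$.

\begin{corollary}
Let $\cG$ be a stack in $E$-vector spaces over a small v-stack $S$. Suppose that its complex lies in the image of $R\tau_*$, v-locally on $S$. Then $\cG=\BC(K)$ for a perfect complex $K$ on $X_S$, and the dual of $\cG$ in the sense of \cite{ALB} is $\BC(K^D)$. Hence Theorem \ref{main} applies to $\cG$.
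\end{corollary}

\begin{proof}
The functor $R\tau_*$ is fully faithful \cite[\S3.1]{ALB}, and perfect complexes satisfy v-descent \cite[\S2.2]{ALB}. So the local preimages glue to a perfect complex $K$. Full faithfulness also gives $R\mathcal{H}om(R\tau_*K,\underline E[1])\cong R\tau_*K^D$.
\end{proof}

This covers the Banach--Colmez space of any flat coherent sheaf with non-negative slopes, even when the rank of its slope zero part jumps.

It also covers the stacks considered in the last remark of \cite[\S3.4]{ALB}. These are v-locally iterated extensions of three pieces: the classifying stack of an $\underline E$-local system, the Banach--Colmez space of a flat coherent sheaf with positive slopes or its dual, and an $\underline E$-local system. The hypothesis holds because the image of $R\tau_*$ is stable under extensions. So the Fourier transform of such a stack is defined and is an equivalence, over any base.

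\subsection{The case of the affine line}

Let $S=\Spa(C,\cO_C)$ and let $K$ be the skyscraper sheaf at an untilt $C^\sharp$. Then $\cG$ and $\cG^\vee$ are both the affine line over $C^\sharp$, and $\cF_\psi$ is Ramero's transform \cite[\S4.2]{ALB}. We keep the assumption that $\Lambda$ is a field.

\begin{example}\label{infinite}
Let $(a_n)$ be a sequence in $C^\sharp$ tending to infinity. The sum of the skyscraper sheaves at the $a_n$ is locally finite, so it is ULA and perverse. Its transform $\bigoplus_n\cL_\psi(-,a_n)[1]$ is therefore ULA and perverse, although all its stalks have infinite dimension. In particular $\cF_\psi$ does not preserve Zariski-constructibility.
\end{example}

We end by showing that Theorem \ref{main}(2) does not extend to all \'etale sheaves. Condition (2) below holds for every $t$-structure whose connective part is defined by bounds on stalks.

\begin{proposition}\label{nogo}
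There are no $t$-structures on $D(\cG)$ and $D(\cG^\vee)$ with the following three properties:
\begin{enumerate}
\item $\cF_\psi$ is $t$-exact;
\item $j_!j^*$ is right $t$-exact for every open immersion $j$, on either side;
\item the constant sheaf on $\cG$ lies in $D^{\le n}$ for some $n$, and $\bigcap_nD^{\le n}=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
A local system is trivial near a classical point. So there are discs $j\colon U\to\cG$ and $j'\colon U'\to\cG^\vee$ around the origins such that $\cL_\psi$ is trivial on $U'\times U$. The compactly supported cohomology of a disc is $\Lambda[-2]$. With the inversion formula, this gives
\[
j'_!j'^*\cF_\psi(j_!\Lambda)\cong j'_!\Lambda[-1],\qquad j_!j^*\cF_\psi^{-1}(j'_!\Lambda)\cong j_!\Lambda[-1].
\]
By (1) and (2), a right $t$-exact functor thus sends $j_!\Lambda$ to $j_!\Lambda[-2]$. So if $j_!\Lambda$ lies in $D^{\le n}$, it lies in $D^{\le n-2}$. By (2) and (3) it lies in some $D^{\le n}$, hence in all of them. It is then zero by (3), which is absurd.
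\end{proof}

\end{document}
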